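\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\iso}{\mathrm{isolated}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{example}{\bf Example}

\title{The linear law for the specific heat\\ of short-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the prediction, going back to Anderson, Halperin and Varma, that the specific heat of a short-range spin glass is linear at low temperature. For the Edwards-Anderson model on $\mathbb{Z}^d$, $d\geq 2$, with Gaussian couplings, the specific heat per site is $\gamma T+O(T^2\log^4(1/T))$, where $\gamma>0$ is $\pi^2/6$ times the density of ground state excitations at zero energy. No assumption is made about the low temperature phase. First, we show that the entropy of any finite range system with continuous disorder is, to leading order, that of independent two-level systems. Next, we bound the specific heat from below, which gives the linear law for the entropy of the random field Ising model. Finally, we prove the matching upper bound for Gaussian spin glasses.
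\end{abstract}
\vspace{0.5cm}

\section{Introduction}

Anderson, Halperin and Varma \cite{AHV} proposed in 1972 that the specific heat of glasses and spin glasses is proportional to the temperature $T$ when $T$ is small, and Phillips \cite{Phillips} independently proposed the same mechanism for glasses. The system is pictured as a dilute gas of independent two-level systems, whose energy gaps have a density $\rho(\varepsilon)$ with $\rho(0)>0$. The specific heat of such a gas is
\begin{equation}
\frac{\pi^2}{6}\rho(0)\,T+O(T^2).
\label{AHVlaw}
\end{equation}
Our goal is to derive this law from a microscopic Hamiltonian. Let $\Lambda=\{1,\ldots,n\}^d$ for $d\geq 2$, and consider the Edwards-Anderson model \cite{EA},
\begin{equation}
H(\sigma)=\sum_{i\sim j}g_{ij}\sigma_i\sigma_j,\qquad G(\sigma)=\frac{\exp \beta H(\sigma)}{Z},\qquad \beta=\frac1T,
\label{HamEA}
\end{equation}
where $\sigma\in\{-1,+1\}^\Lambda$, the sum is over nearest neighbor edges and the couplings $g_{ij}$ are independent standard Gaussian. Its specific heat is
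\begin{equation}
C(T)=\beta^2\,\e\bigl(\la H^2\ra-\la H\ra^2\bigr),
\label{defC}
\end{equation}
where $\la\,\cdot\,\ra$ is the Gibbs average.

The law (\ref{AHVlaw}) is known from exact solutions of some one-dimensional models, such as those in \cite{NL}. Monthus and Le Doussal \cite{MLD} identified the two-level systems of the random field Ising chain, and we refer to their paper for a survey of the evidence for (\ref{AHVlaw}) in other models. For (\ref{HamEA}) with $d=2$, the simulations of Houdayer and Hartmann \cite{HH} show roughly linear behavior, but leave the true asymptotics undecided. On the rigorous side, the best upper bound known to us comes from the recently discovered concavity of $\e\log Z$ in the variances of the couplings (see \cite{ALMP, CHI}). Concavity in $\beta^2$ means that
\begin{equation}
C(T)\leq \beta\,\e\la H\ra\leq \frac{d\,|\Lambda|}{T},
\label{oldbound}
\end{equation}
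and this bound diverges as $T\to0$. One difficulty is that the volume goes to infinity first, so the Gibbs measure need not be a small perturbation of the ground state. Another is that $C(T)$ is a second derivative of the free energy, so it could be large near a phase transition even if the entropy is small.

\smallskip
To state the result, we use the critical values and critical droplets of Newman and Stein \cite{NS}. For an edge $e=(i,j)$, maximize $H$ under each of the two constraints $\sigma_i\sigma_j=\pm1$. Let $t_e$ be the value of $g_e$ at which the two maxima are equal, and let $N_e$ be the number of bonds on which the two maximizers differ. With $\varphi$ the standard Gaussian density, let
\begin{equation}
\gamma_\Lambda=\frac{\pi^2}{6}\,\frac{1}{|\Lambda|}\sum_{e}\e\,\frac{\varphi(t_e)}{N_e}.
\label{gammaL}
\end{equation}
The cheapest excitation that changes the bond $e$ has energy $2|g_e-t_e|$ and changes $N_e$ bonds, so $\gamma_\Lambda$ is the coefficient in (\ref{AHVlaw}), per site. We will prove that there are constants $K$ and $T_0>0$, depending only on $d$, such that
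\begin{equation}
\Bigl|\frac{C(T)}{|\Lambda|}-\gamma_\Lambda T\Bigr|\leq KT^2\log^4\frac1T
\label{main1}
\end{equation}
for all $n$ and all $T\leq T_0$, with free or fixed boundary conditions. Moreover, $\gamma_\Lambda$ converges to a limit $\gamma_d\in(0,\infty)$, and
\begin{equation}
\limsup_{n\to\infty}\Bigl|\frac{C(T)}{|\Lambda|}-\gamma_d T\Bigr|\leq KT^2\log^4\frac1T
\label{main2}
\end{equation}
for free, fixed and periodic boundary conditions. This is (\ref{AHVlaw}), except for the logarithmic factor in the remainder. It holds whether or not the model has spin glass order or replica symmetry breaking.

\smallskip
The proof never compares the Gibbs measure with the ground state. Instead, we locate the two-level systems of the Gibbs measure at temperature $T$, and show that they determine both the entropy $S(T)$ and the specific heat to leading order. Their contributions to these two quantities are equal on average, and we obtain
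\begin{equation}
|C(T)-S(T)|\leq K|\Lambda|\,T^2\log^4\frac1T.
\label{main3}
\end{equation}
Since $C=TS'$, this is a differential inequality for $S(T)/T$, which can be integrated down to $T=0$.

In Sections \ref{SecEnt} and \ref{SecLow} we compute the entropy and prove the lower bound on $C(T)$ in (\ref{main3}). These steps hold for general finite range models with continuous disorder, and they imply that the entropy density is asymptotically linear, for example, in the random field Ising model. In Section \ref{SecBL} we bound the energy fluctuations of a Gaussian spin glass by the number of directions in which its bonds fluctuate. This already improves (\ref{oldbound}) to order $T\log(1/T)$ per edge on an arbitrary graph. In Section \ref{SecMain} we combine these results to prove (\ref{main1}) and (\ref{main2}), as well as the linear law for spin glasses in a Gaussian field on graphs of bounded degree.

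\section{Entropy at low temperature}\label{SecEnt}

We will work in a setting where the disorder is coupled to each variable separately. In the Edwards-Anderson model these variables will be the bonds $\sigma_i\sigma_j$. Let $E$ be a finite set and, for $s\in\{-1,+1\}^E$, let
\begin{equation}
H(s)=\sum_{e\in E}g_es_e+\sum_{A\in\mathcal{A}}U_A(s_A)+U_0(s_{E_0}).
\label{Ham}
\end{equation}
Here $\mathcal{A}$ is a family of subsets of $E$, $E_0\subseteq E$, and $U_A$ and $U_0$ are non-random functions with values in $[-\infty,\infty)$. The value $-\infty$ describes a hard constraint. We assume that each $s_e$ takes both values on the set $\Sigma=\{H>-\infty\}$.

Two different points of $E$ are called neighbors if some $A\in\mathcal{A}$ contains both. For $B\subseteq E$, we write $\partial B$ for the set of points outside $B$ that have a neighbor in $B$. We fix $\Delta\geq2$ and suppose that
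\begin{enumerate}
\item[(a)] each point has at most $\Delta$ neighbors;
\item[(b)] the $g_e$ are independent, and their densities $\varphi_e$ are bounded by $\Delta$ and $\Delta$-Lipschitz.
\end{enumerate}
The term $U_0$ need not be local. It is included to cover periodic boundary conditions, and in most examples $E_0=\emptyset$.

Let $G$ be the Gibbs measure on $\Sigma$, let $C(T)$ be given by (\ref{defC}) and let $S(T)=-\e\la\log G(s)\ra$. Direct differentiation shows that $C(T)=TS'(T)$. The constants $K$, $T_0\in(0,1/8]$ and those implied by $O(\cdot)$ will depend only on $\Delta$, and $K$ may change from line to line. We abbreviate
$$
L=\log\frac1T,\qquad \mathcal{R}=\bigl(T^2|E|+|E_0|\bigr)L^4.
$$

The positive temperature versions of $t_e$ and $N_e$ are defined by
\begin{align}
x_e&=\log\frac{G(s_e=1)}{G(s_e=-1)}=2\beta(g_e-t_e),
\label{defx}\\
N_e&=\#\bigl\{f\in E: \bigl|\la s_f\,|\,s_e=1\ra-\la s_f\,|\,s_e=-1\ra\bigr|>1\bigr\}.
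\label{defN}
\end{align}
Notice that $N_e\geq1$, and that neither $t_e$ nor $N_e$ depends on $g_e$. Let
\begin{equation}
\gamma(T)=\frac{\pi^2}{6}\sum_{e\in E}\e\,\frac{\varphi_e(t_e)}{N_e}.
\label{defgamma}
\end{equation}
Almost surely, $H$ has a unique maximizer on each of the sets $\{s_e=\pm1\}$. Therefore, for a fixed system, $t_e$ and $N_e$ converge as $T\to0$ to the ground state quantities described in the introduction. By bounded convergence, $\gamma(T)$ converges to the corresponding sum, which we denote by $\gamma(0)$.

\begin{theorem}\label{ThEnt}
If $T\leq T_0$ then
\begin{equation}
|S(T)-T\gamma(T)|\leq K\mathcal{R}.
\label{eqEnt}
\end{equation}
\end{theorem}

\begin{proof}
For a $\pm1$-valued function $\xi$ of $s$, let $q(\xi)=\min(G(\xi=1),G(\xi=-1))$. Let
$$
\eta=T^7,\qquad \delta=T^4,\qquad \ell=\lceil T^{-2}\rceil.
$$
We call a point $e$ \emph{active} if $q(s_e)>\eta$. Two active neighbors $e,f$ are \emph{linked} if $q(s_es_f)\leq\eta$, and otherwise they form a \emph{bad pair}. These notions depend on the disorder.

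\smallskip
\emph{Step 1. Bad pairs are rare.} Any two points of $\{-1,+1\}^2$ form a level set of one of the functions $s_e$, $s_f$, $s_es_f$. So, if $e,f$ is a bad pair, then at least three of the four probabilities $G_{a,b}=G(s_e=a,s_f=b)$ exceed $\eta/2$. These three can be written as $G_{a,b}$, $G_{-a,b}$ and $G_{a,-b}$ for some $a,b$. We have
$$
\log\frac{G_{a,b}}{G_{-a,b}}=2\beta a(g_e-t'),\qquad \log\frac{G_{a,b}}{G_{a,-b}}=2\beta b(g_f-t''),
$$
where $t'$ and $t''$ depend on neither $g_e$ nor $g_f$. Given $a,b$ and the rest of the disorder, this confines each of $g_e$ and $g_f$ to an interval of length $T\log(2/\eta)$. Hence
\begin{equation}
\mathbb{P}(e,f\mbox{ is a bad pair})\leq KT^2L^2.
\label{bad}
\end{equation}
This is a two-variable form of the isolation argument of \cite{MVV}. Tuning two couplings to make three sectors degenerate is also used, for a lower bound, in \cite{FPR}.

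\smallskip
\emph{Step 2. Blocks.} The links form a graph on the active points. Take a component of this graph, of size $k$, and a rooted spanning tree of it. As long as at least $\ell$ points remain, remove a minimal set of size at least $\ell$ that consists of a vertex and all its remaining descendants. Such a set has at most $1+\Delta(\ell-1)\leq\Delta\ell$ points. The removed sets, together with the remainder if it is not empty, will be called \emph{blocks}. Each block is connected by links. If a component is split into more than one block then $k\geq\ell$, and it is split into at most $2k/\ell$ blocks.

A block $B$ is \emph{isolated} if $B\cap E_0=\emptyset$ and no point of $\partial B$ is active. The other blocks are \emph{exceptional}, and $X$ will denote their number. An exceptional block belongs to a component that was split, or meets $E_0$, or contains a member of a bad pair. By (\ref{bad}),
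\begin{equation}
\e X\leq \frac{2|E|}{\ell}+|E_0|+KT^2L^2|E|\leq KT^2L^2|E|+|E_0|.
\label{EX}
\end{equation}

If $e$ is not active, let $\tau_e$ be the more likely value of $s_e$. In each block $B$, choose a point $r=r(B)$ and set $\tau_r=1$. Extend $\tau$ to $B$ along a spanning tree of links, so that $\tau_e\tau_f$ is the more likely value of $s_es_f$ on each edge of the tree. Let $\Omega_B^{\pm}$ be the event that $s_B=\pm\tau_B$ and, if $B$ is isolated, that in addition $s_{\partial B}=\tau_{\partial B}$. Let $\Omega_B=\Omega_B^+\cup\Omega_B^-$. If $T_0$ is small enough, the union bound gives
\begin{equation}
G(\Omega_B^c)\leq(\Delta+\Delta^2)\ell\eta\leq\delta.
\label{Omega}
\end{equation}
For an isolated block, each term of $H$ that involves $B$ depends only on $s_{B\cup\partial B}$. Thus $s_B$ is conditionally independent of the remaining coordinates given $s_{\partial B}$. We will refer to this as the Markov property.

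\smallskip
\emph{Step 3. Sums over isolated blocks.} The entropy and the specific heat of a two-level system with log-odds $x$ are
$$
h(x)=\log(1+e^{-|x|})+\frac{|x|}{1+e^{|x|}},\qquad v(x)=\frac{x^2e^x}{(1+e^x)^2}.
$$
Both functions are even, and both have integral $\pi^2/3$ over $\Reals$. Let $\psi$ be either of them. We claim that
\begin{equation}
\sum_{e\in E}\frac{\psi(x_e)}{N_e}=\sum_{B\ \iso}\psi(x_{r(B)})+O\bigl(X+T^2|E|\bigr).
\label{blocksum}
\end{equation}
As a function of $q(s_e)\in[0,1/2]$, the quantity $\psi(x_e)$ vanishes at zero and is H\"older continuous with exponent $3/4$. By (\ref{Omega}), $|q(s_e)-q(s_r)|\leq\delta$ for $e\in B$, so $\psi(x_e)=\psi(x_r)+O(T^3)$. The points that are not active, and the blocks with $q(s_r)<2T^3$, contribute $O(T^2|E|)$ to both sides of (\ref{blocksum}).

Consider a block with $q(s_r)\geq2T^3$, and let $e\in B$. Then $q(s_e)\geq T^3$, so, conditionally on either value $a$ of $s_e$, the event $\Omega_B$ fails with probability at most $T\leq1/8$. For $f\in B$, it follows that $\la s_f\,|\,s_e=a\ra$ is within $2T$ of $a\tau_e\tau_f$. Hence $N_e\geq|B|$, and the block contributes $O(1)$ to the left hand side. This takes care of the exceptional blocks. If $B$ is isolated then, by the Markov property, $s_{E\setminus B}$ has the same law given $\Omega_B^+$ and given $\Omega_B^-$. For $f\notin B$, the difference in (\ref{defN}) is therefore at most $4T<1$. This shows that $N_e=|B|$, and (\ref{blocksum}) follows.

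Let $\e_e$ be the expectation in $g_e$ alone. Since $\varphi_e$ is Lipschitz, (\ref{defx}) gives
$$
\e_e\,\psi(x_e)=\frac T2\int\psi(x)\,\varphi_e\Bigl(t_e+\frac{Tx}{2}\Bigr)dx=\frac{\pi^2}{6}T\varphi_e(t_e)+O(T^2).
$$
Since $N_e$ does not depend on $g_e$, we conclude from (\ref{EX}) and (\ref{blocksum}) that
\begin{equation}
\e\sum_{B\ \iso}\psi(x_{r(B)})=T\gamma(T)+O(\mathcal{R})\quad\mbox{ for }\psi=h\mbox{ and for }\psi=v.
\label{TLS}
\end{equation}

\smallskip
\emph{Step 4. The entropy.} Let $\Ent$ denote the Shannon entropy under $G$. The configuration $s$ is determined by the variables $s_{r(B)}$, the products $s_es_{r(B)}$ for $e\in B$, and the coordinates that are not active. Each variable of the last two kinds has entropy $O(T^3)$. By subadditivity,
$$
\Ent(s)\leq\sum_{B\ \iso}h(x_{r(B)})+X\log2+KT^3|E|.
$$
In the other direction, the chain rule and the Markov property give
\begin{align*}
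\Ent(s)&\geq\sum_{B\ \iso}\Ent\bigl(s_{r(B)}\,|\,s_{E\setminus B}\bigr)
=\sum_{B\ \iso}\Ent\bigl(s_{r(B)}\,|\,s_{\partial B}\bigr)\\
&\geq\sum_{B\ \iso}\bigl(h(x_{r(B)})-\Ent(s_{\partial B})\bigr)
\geq\sum_{B\ \iso}h(x_{r(B)})-KT^3|E|,
\end{align*}
because the points of $\partial B$ are not active and $\sum_B|\partial B|\leq\Delta|E|$. Taking expectations and using (\ref{EX}) and (\ref{TLS}), we get (\ref{eqEnt}).
\end{proof}

\section{Lower bound on the specific heat}\label{SecLow}

To study the specific heat, we will exchange two replicas on the components of their disagreement set, as in van den Berg \cite{vdB}. Let $s^1,s^2$ be independent samples from $G$ and let $D=\{e:s^1_e\neq s^2_e\}$. Let $D_1,D_2,\ldots$ be the connected components of $D$, where two points are adjacent if they are neighbors or if both belong to $E_0$. Then no term of $H$ involves two different components. Let $H_i$ be the sum of the terms of $H$ that involve $D_i$, and let
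$$
Y_i=\beta\bigl(H_i(s^1)-H_i(s^2)\bigr),\quad\mbox{ so that }\quad\beta\bigl(H(s^1)-H(s^2)\bigr)=\sum_iY_i.
$$
Exchanging $s^1$ and $s^2$ on $D_j$ preserves $D$ and $H(s^1)+H(s^2)$, so it preserves the law of the two replicas given $D$. It changes the sign of $Y_j$ and does not change $Y_i$ for $i\neq j$. Therefore, the cross terms in the variance vanish and
\begin{equation}
C(T)=\frac12\,\e\Bigl\la\sum_iY_i^2\Bigr\ra.
\label{Csum}
\end{equation}
Let $M=8L$ and define the truncated specific heat by
\begin{equation}
C_0(T)=\frac12\,\e\Bigl\la\sum_i\min(Y_i^2,M^2)\Bigr\ra\leq C(T).
\label{defC0}
\end{equation}

\begin{theorem}\label{ThLow}
If $T\leq T_0$ then
\begin{equation}
|C_0(T)-S(T)|\leq K\mathcal{R}.
\label{eqLow}
\end{equation}
In particular, $C(T)\geq S(T)-K\mathcal{R}$.
\end{theorem}

\begin{proof}
We use the blocks from the previous section. Given the replicas, let $\mathcal{I}$ consist of the points of $D$ that are not active, together with all points of the blocks $B$ for which $s^1$ or $s^2$ is not in $\Omega_B$. By (\ref{Omega}),
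\begin{equation}
\la|\mathcal{I}|\ra\leq2\delta|E|.
\label{irreg}
\end{equation}
A block that does not meet $\mathcal{I}$ is either disjoint from $D$ or, being connected, contained in one component $D_i$. In the second case, if the block is isolated then it is equal to $D_i$, because the replicas agree on its boundary. Thus, with at most $X+|\mathcal{I}|$ exceptions, each component is an isolated block $B$ such that
\begin{equation}
(s^1,s^2)\in(\Omega_B^+\times\Omega_B^-)\cup(\Omega_B^-\times\Omega_B^+).
\label{flip}
\end{equation}
Conversely, let $B$ be isolated and write $a_B=G(\Omega_B^+)$ and $b_B=G(\Omega_B^-)$. The event (\ref{flip}) has probability $2a_Bb_B$. On this event $B$ is a component $D_i$ and, by the Markov property, $|Y_i|=|\log(a_B/b_B)|$. It follows that
$$
\frac12\Bigl\la\sum_i\min(Y_i^2,M^2)\Bigr\ra=\sum_{B\ \iso}\Psi(a_B,b_B)+O\bigl(M^2(X+\delta|E|)\bigr),
$$
where $\Psi(a,b)=ab\min(\log^2(a/b),M^2)$, and $\Psi=0$ if $ab=0$.

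On $[0,1]^2$, the function $\Psi$ is $(M^2+2M)$-Lipschitz in each variable. The numbers $a_B$ and $b_B$ are within $\delta$ of $G(s_r=1)$ and $G(s_r=-1)$. The value of $\Psi$ at these two probabilities differs from $v(x_r)$ by at most $\sup_{x\geq M}x^2e^{-x}=M^2e^{-M}$. Hence $\Psi(a_B,b_B)=v(x_{r(B)})+O(M^2\delta)$. Now (\ref{EX}) and (\ref{TLS}) give $C_0(T)=T\gamma(T)+O(\mathcal{R})$, and it remains to apply Theorem \ref{ThEnt}.
\end{proof}

The comparison of $C$ with $S$ is useful because of the identity
\begin{equation}
\frac{d}{dT}\,\frac{S(T)}{T}=\frac{C(T)-S(T)}{T^2}.
\label{ODE}
\end{equation}
Since $\int_0^T\log^4(1/u)\,du\leq KTL^4$, Theorem \ref{ThLow} implies that, when $E_0=\emptyset$,
\begin{equation}
\frac{S(T')}{T'}\leq\frac{S(T)}{T}+K|E|TL^4\quad\mbox{ for }0<T'\leq T\leq T_0.
\label{mono}
\end{equation}
By Theorem \ref{ThEnt}, the left hand side tends to $\gamma(0)$ as $T'\to0$.

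\begin{example}[Random field Ising model]\label{ExRFIM}\rm
On the box $\Lambda$ with free boundary conditions, let
$$
H(\sigma)=\sum_{i\in\Lambda}g_i\sigma_i+J\sum_{i\sim j}\sigma_i\sigma_j,
$$
where $J>0$ and the $g_i$ are i.i.d.\ with finite mean and an everywhere positive Lipschitz density. This is (\ref{Ham}) with $E=\Lambda$ and $E_0=\emptyset$. If the fields at all $2d$ neighbors of an interior site $i$ exceed $2dJ$, then these neighbors have spin $+1$ in both constrained ground states, so $N_i=1$ and $t_i=-2dJ$ at $T=0$. Hence $\liminf_n\gamma(0)/|\Lambda|>0$.

It is standard that $F(T)=\lim_n T|\Lambda|^{-1}\e\log Z$ exists. These functions of $T$ are convex, with derivatives $S(T)/|\Lambda|$, so $S(T)/|\Lambda|\to F'(T)$ wherever $F$ is differentiable. At the other points, let $F'$ be the right derivative. By Theorem \ref{ThEnt}, $F'(T)\leq KT$ for small $T$. Letting $n\to\infty$ in (\ref{mono}), then $T'\to0$ and then $T\to0$, we see that the upper limit of $F'(T)/T$ at zero does not exceed the lower limit. Letting $T'\to0$ first shows that this limit is positive. Thus the entropy density satisfies
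\begin{equation}
F'(T)=\gamma T+o(T)\quad\mbox{ for some }\gamma\in(0,\infty).
\label{RFIM1}
\end{equation}
In infinite volume, the specific heat divided by the temperature is the measure $dF'$. By Theorem \ref{ThLow}, $dF'(u)\geq(\gamma-o(1))\,du$ as $u\to0$. Together with (\ref{RFIM1}), this gives the linear law in total variation,
\begin{equation}
\frac1T\int_0^T\bigl|dF'(u)-\gamma\,du\bigr|\to0\quad\mbox{ as }T\to0.
\label{RFIM2}
\end{equation}
\end{example}

\section{Energy fluctuations under Gaussian disorder}\label{SecBL}

The estimate (\ref{RFIM2}) still allows the specific heat to be large at exceptional temperatures. For spin glasses we can exclude this. From now on we assume, in addition to (a) and (b), that
\begin{enumerate}
\item[(c)] the functions $U_A$ and $U_0$ take only the values $0$ and $-\infty$, the set $\Sigma$ is a group under coordinatewise multiplication, and the $g_e$ are centered Gaussian with variances at most one.
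\end{enumerate}
Then $H(s)=g\cdot s$ on $\Sigma$, and the partition function has the gauge symmetry $Z(\varepsilon g)=Z(g)$ for $\varepsilon\in\Sigma$. In the notation of the previous section,
$$
Y_i=\beta\,g\cdot u_i,\quad\mbox{ where }\quad u_i=(s^1-s^2)\mathbf{1}_{D_i}\in\Reals^E.
$$

We will use the inequality of Brascamp and Lieb \cite[Theorem 4.1]{BL}. If a probability measure on $\Reals^E$ has density $e^{-\Phi}$, where $\Phi$ is $C^2$ with positive definite Hessian, then any square integrable $C^1$ function $f$ satisfies
\begin{equation}
\operatorname{Var}(f)\leq\int\nabla f\cdot(\nabla^2\Phi)^{-1}\nabla f\;e^{-\Phi}.
\label{BLineq}
\end{equation}
The idea of applying (\ref{BLineq}) to the disorder conditioned on two replicas is taken from Aronow, Lopatto, Marinari and Parisi \cite{ALMP}; for related uses of log-concavity, see \cite{BM, CHI}. To prove concavity in the variances, it is enough to bound the Hessian from below by the identity matrix. Here we keep the part of the Hessian that comes from $\log Z$, which is of order $\beta^2$ in the directions in which the system fluctuates.

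\begin{theorem}\label{ThBL}
Let $\chi$ be an odd $C^1$ function with $|\chi'|\leq1$, and let $V$ be a linear subspace of $\Reals^E$, which may depend measurably on the disorder. Then, for any $T>0$,
\begin{equation}
\e\Bigl\la\sum_i\chi(Y_i)^2\Bigr\ra\leq\e\dim V+\beta^2\,\e\Bigl\la\sum_i\chi'(Y_i)^2\operatorname{dist}(u_i,V)^2\Bigr\ra.
\label{eqBL}
\end{equation}
\end{theorem}

\begin{proof}
Under the joint law of the disorder and the replicas, the conditional density of $g$ given $(s^1,s^2)$ is proportional to $e^{-\Phi(g)}$, where
$$
\Phi(g)=\sum_{e\in E}\frac{g_e^2}{2\operatorname{Var}(g_e)}-\beta\,g\cdot(s^1+s^2)+2\log Z(g).
$$
If $\Gamma=\Gamma(g)$ is the covariance matrix of $s$ under $G$, then $\nabla^2\Phi\geq\Id+2\beta^2\Gamma$ in the sense of quadratic forms.

Let $\varepsilon^i$ be equal to $-1$ on $D_i$ and to $+1$ elsewhere. Exchanging the replicas on $D_i$ turns $s^1$ into $\varepsilon^is^1$, so $\varepsilon^is^1\in\Sigma$ and, since $\Sigma$ is a group, $\varepsilon^i\in\Sigma$. The vector $s^1+s^2$ vanishes on $D_i$, and therefore $\Phi(\varepsilon^ig)=\Phi(g)$. The map $g\mapsto\varepsilon^ig$ changes the sign of $Y_i$, so $\chi(Y_i)$ has conditional mean zero. We apply (\ref{BLineq}) to $\chi(Y_i)$, sum over $i$ and average over the replicas. This gives
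\begin{equation}
\e\Bigl\la\sum_i\chi(Y_i)^2\Bigr\ra\leq\e\tr\bigl(W(\Id+2\beta^2\Gamma)^{-1}\bigr),
\qquad W=\beta^2\Bigl\la\sum_i\chi'(Y_i)^2u_iu_i^{\mathsf T}\Bigr\ra.
\label{trace}
\end{equation}
Exchanging the replicas on $D_j$ changes the sign of $u_j$ and does not change the other $u_i$. As in (\ref{Csum}), it follows that
$$
W\leq\beta^2\Bigl\la\sum_iu_iu_i^{\mathsf T}\Bigr\ra=\beta^2\bigl\la(s^1-s^2)(s^1-s^2)^{\mathsf T}\bigr\ra=2\beta^2\Gamma.
$$
Since inversion reverses the order of positive definite matrices, the trace in (\ref{trace}) is at most $\tr P$, where $P=W(\Id+W)^{-1}$. We have both $P\leq\Id$ and $P\leq W$. Let $\Pi$ be the orthogonal projection onto $V^\perp$. Using the first bound on $V$ and the second on $V^\perp$,
$$
\tr P\leq\dim V+\tr(\Pi W)=\dim V+\beta^2\Bigl\la\sum_i\chi'(Y_i)^2|\Pi u_i|^2\Bigr\ra.
$$
Taking expectations proves (\ref{eqBL}).
\end{proof}

\begin{example}[Spin glass on an arbitrary graph]\rm
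Consider (\ref{HamEA}) on any finite graph with edge set $E$. The bond variables $s_e=\sigma_i\sigma_j$ range over a group $\Sigma$, and we can take $\mathcal{A}=\emptyset$ and $E_0=E$. With $\chi(y)=y$ and $V=\Reals^E$, Theorem \ref{ThBL} and (\ref{Csum}) give
\begin{equation}
C(T)\leq\frac{|E|}{2}\quad\mbox{ for all }T>0.
\label{half}
\end{equation}
This holds for every model that satisfies (c). Next, let $V$ be spanned by the coordinate vectors of the edges with $q(s_e)>T^3$. Such an edge has $|x_e|\leq3L$, so $\e\dim V\leq KTL|E|$ by (\ref{defx}). Each of the other edges belongs to $D$ with probability at most $2T^3$, so the last term in (\ref{eqBL}) is at most $8T|E|$. Therefore, for $T\leq T_0$,
\begin{equation}
C(T)\leq K|E|\,T\log\frac1T,
\label{anygraph}
\end{equation}
where $K$ and $T_0$ do not depend on the graph.
\end{example}

\section{The linear law for spin glasses}\label{SecMain}

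We can now show that the truncation in (\ref{defC0}) is harmless. We will apply Theorem \ref{ThBL} only to the large values of $Y_i$, so that the isolated blocks do not have to be included in $V$.

\begin{theorem}\label{ThMain}
Suppose that (a), (b) and (c) hold and $T\leq T_0$. Then
\begin{equation}
|C(T)-S(T)|\leq K\mathcal{R}.
\label{eqCS}
\end{equation}
If, in addition, $E_0=\emptyset$ then
\begin{equation}
|C(T)-\gamma(0)T|+|S(T)-\gamma(0)T|\leq K|E|\,T^2\log^4\frac1T.
\label{eqMain}
\end{equation}
\end{theorem}

\begin{proof}
Choose an odd $C^1$ function $\chi$ with $0\leq\chi'\leq1$, such that $\chi'=0$ on $[0,M/2]$ and $\chi'=1$ on $[3M/4,\infty)$. Then $|\chi(y)|\geq|y|/4$ for $|y|\geq M$ and, by (\ref{Csum}) and (\ref{defC0}),
\begin{equation}
0\leq C(T)-C_0(T)\leq8\,\e\Bigl\la\sum_i\chi(Y_i)^2\Bigr\ra.
\label{tail}
\end{equation}
Let $V$ be spanned by the vectors $\tau\mathbf{1}_B$ over all exceptional blocks $B$, so that $\dim V=X$.

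Recall the set $\mathcal{I}$ from the proof of Theorem \ref{ThLow}, and consider a component $D_i$. The set $D_i\setminus\mathcal{I}$ is a union of blocks, and $u_i=\pm2\tau$ on each of them. If all these blocks are exceptional then $\operatorname{dist}(u_i,V)^2\leq4|D_i\cap\mathcal{I}|$. Otherwise, $D_i$ is an isolated block $B$ and (\ref{flip}) holds. In this case $|u_i|^2=4|B|$, and $\chi'(Y_i)$ vanishes unless $|\log(a_B/b_B)|>M/2$. Under the last condition, the probability of (\ref{flip}) is
$$
2a_Bb_B\leq2e^{-M/2}=2T^4.
$$
Adding up the two cases and using (\ref{irreg}),
$$
\Bigl\la\sum_i\chi'(Y_i)^2\operatorname{dist}(u_i,V)^2\Bigr\ra\leq4\la|\mathcal{I}|\ra+8T^4\sum_{B\ \iso}|B|\leq16T^4|E|.
$$
By Theorem \ref{ThBL} and (\ref{EX}), the right hand side of (\ref{tail}) is at most $8\,\e X+128T^2|E|\leq K\mathcal{R}$. Together with Theorem \ref{ThLow}, this proves (\ref{eqCS}).

If $E_0=\emptyset$ then (\ref{ODE}) and (\ref{eqCS}) show that the derivative of $S(T)/T$ is at most $K|E|L^4$ in absolute value. By Theorem \ref{ThEnt}, $S(T)/T\to\gamma(0)$ as $T\to0$. Integrating from zero,
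$$
\Bigl|\frac{S(T)}{T}-\gamma(0)\Bigr|\leq K|E|TL^4.
$$
This is the bound on $S(T)$ in (\ref{eqMain}), and the bound on $C(T)$ follows from (\ref{eqCS}).
\end{proof}

\begin{example}[Edwards-Anderson model]\label{ExEA}\rm
Consider (\ref{HamEA}) with free boundary conditions, let $E$ be the set of edges of $\Lambda$, and let $s_e=\sigma_i\sigma_j$. A vector $s$ comes from a spin configuration exactly when its product around each plaquette is equal to one. We take $\mathcal{A}$ to be the set of plaquettes, with $U_A$ enforcing this constraint, and $E_0=\emptyset$. Each edge has at most $6(d-1)$ neighbors.

For a fixed, non-random boundary condition, $E$ also contains the edges leaving $\Lambda$. After changing the signs of some couplings, we can assume that the boundary spins are $+1$. The same description of $\Sigma$ then applies if we set $s_e=1$ on all the other edges of $\mathbb{Z}^d$, because the complement of $\Lambda$ is connected. In both cases $\gamma(0)=|\Lambda|\gamma_\Lambda$, and (\ref{eqMain}) gives (\ref{main1}).

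For periodic boundary conditions, we must also require that the product of $s$ is equal to one along a closed line in each of the $d$ directions. Let $E_0$ be the set of the $dn$ edges on these lines, and let $U_0$ enforce these constraints.

It is standard that $T|\Lambda|^{-1}\e\log Z$ converges to a limit $F(T)$, which is the same for all these boundary conditions. The second derivative of this function in $T$ is $C(T)/(T|\Lambda|)$, which is at most $K/T$ by (\ref{half}). Hence $F$ is continuously differentiable, and $S(T)/|\Lambda|\to F'(T)$ for every $T>0$. By (\ref{eqMain}), for free or fixed boundary conditions,
$$
\limsup_{n\to\infty}\Bigl|\gamma_\Lambda-\frac{F'(T)}{T}\Bigr|\leq KTL^4.
$$
Since $T$ can be taken arbitrarily small, $\gamma_\Lambda$ converges to $\gamma_d=\lim_{T\to0}F'(T)/T$, and
\begin{equation}
F'(T)=\gamma_dT+O(T^2L^4),\qquad F(T)=F(0+)+\frac{\gamma_d}{2}T^2+O(T^3L^4).
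\label{Fexp}
\end{equation}
Because $|E_0|/|\Lambda|\to0$, the bounds (\ref{eqCS}) and (\ref{Fexp}) imply (\ref{main2}) for all three boundary conditions.

It remains to check that $\gamma_d>0$. Let $Q\subseteq\Lambda$ be a cube of side three with center $i$, let $e$ be an edge at $i$, and fix a spanning tree of $Q\setminus\{i\}$. Consider the event that all couplings on this tree exceed $2d3^d$, while all the other couplings that touch $Q$, except $g_e$, lie in $[-1,1]$. Its probability is bounded below by a positive constant that depends only on $d$. On this event, the spins in $Q\setminus\{i\}$ are all equal in both constrained ground states. Indeed, otherwise we could increase $H$ by aligning them and choosing $\sigma_i$ so as to preserve $s_e$. The two ground states then differ exactly on the $2d$ bonds at $i$, so $N_e=2d$ and $|t_e|\leq2d$. By (\ref{gammaL}), $\gamma_d>0$.
\end{example}

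\begin{example}[Spin glass in a Gaussian field]\rm
On any finite graph with vertex set $\Lambda$ and degrees at most $k$, let
$$
H(\sigma)=\sum_{i\sim j}g_{ij}\sigma_i\sigma_j+\lambda\sum_{i\in\Lambda}g_i\sigma_i,
$$
where $\lambda>0$ and all the coefficients $g_{ij}$, $g_i$ are independent standard Gaussian. Let $E$ consist of the vertices and the edges, with $s_i=\sigma_i$ and $s_{ij}=\sigma_i\sigma_j$. The group $\Sigma$ is defined by the local constraints $s_is_js_{ij}=1$, so $E_0=\emptyset$ for every graph. After rescaling $H$ and $T$ to make the variances at most one, Theorem \ref{ThMain} gives
\begin{equation}
|C(T)-\gamma(0)T|\leq K|\Lambda|\,T^2\log^4\frac1T
\end{equation}
for $T\leq T_0$, where $K$ and $T_0$ depend only on $k$ and $\lambda$. Placing strong fields on the neighbors of a site, as in Example \ref{ExRFIM}, shows that $\gamma(0)/|\Lambda|$ is bounded below by a positive constant. This covers lattices in a random field and also random regular graphs. By contrast, the specific heat of the Sherrington-Kirkpatrick model is predicted to be of order $T^2$ \cite{TAP}.
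\end{example}

\noindent
\textbf{Remark.} We do not know how to remove the logarithmic factor from (\ref{eqMain}) and obtain the remainder $O(T^2)$ in (\ref{AHVlaw}). Assumption (c) was used only for the upper bound on $C(T)$. For the Edwards-Anderson model with i.i.d.\ couplings that have finite mean and an everywhere positive Lipschitz density, symmetric or not, the bond representation and the positivity argument of Example \ref{ExEA} still apply. The reasoning of Example \ref{ExRFIM} then gives (\ref{RFIM1}) and (\ref{RFIM2}), but not the linear law for $C(T)$ at each individual temperature.

\end{document}
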